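\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{DimThm}{Dimension Theorem~\ref{theorem:dimension}}
\newtheorem*{OrbThm}{Orbit Theorem~\ref{theorem:orbits}}
\newtheorem*{CovThm}{Covering Theorem~\ref{theorem:covering}}
\newtheorem*{ExtThm}{Extension Theorem~\ref{theorem:extension}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb R}
\def\PL{\textnormal{PL}}
\def\GL{\textnormal{GL}}
\def\SL{\textnormal{SL}}
\def\PGL{\textnormal{PGL}}
\def\Homeo{\textnormal{Homeo}}
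\def\supp{\textnormal{supp}}
\def\fix{\textnormal{fix}}
\def\fro{\textnormal{fro}}
\def\Lip{\textnormal{Lip}}
\def\Lk{\textnormal{Lk}}
\def\Int{\textnormal{int}}
\def\Id{\textnormal{Id}}

\begin{document}

\title{Homomorphisms between groups of PL homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a homomorphism from the identity component of the group of PL homeomorphisms
of an $m$-manifold to the group of compactly supported PL homeomorphisms of a polyhedron of
dimension less than $m$ has abelian image. This settles the PL version of a question of Ghys.
For targets of any dimension, we show that each orbit of the commutator subgroup is a point or
a covering of a configuration space. We also describe the actions in dimension $m$, and show that
the action on a connected boundary of dimension at least 2 extends to the manifold it bounds only
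when that manifold is homeomorphic to a ball.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the ways in which the group of PL homeomorphisms of one manifold
can act by PL homeomorphisms on another manifold, or on a polyhedron. No continuity is assumed
of the homomorphism defining the action.

Ghys \cite{Ghys} raised two problems of this kind for diffeomorphism groups. Can such a group act
on a manifold of smaller dimension? And when does its action on the boundary of a manifold extend
over the interior? Targets of dimension 1 were treated by Mann \cite{Mann_homomorphisms} and
Militon \cite{Militon}. Hurtado \cite{Hurtado} answered the first question in the $C^\infty$
category. Chen and Mann \cite{Chen_Mann} answered it for homeomorphism groups, classified the orbits of
actions, and solved the extension problem.

These proofs begin by showing that abstract homomorphisms are continuous. The tools for this
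(distortion in \cite{Hurtado}, and the automatic continuity theorem of \cite{Mann_continuity}) depend on
infinite compositions, which leave the PL category. Indeed the PL group has no Polish topology
\cite{Mann_Polish}. For PL groups, isomorphisms fall under Rubin's reconstruction theory \cite{Rubin},
and much is known about actions in dimension 1; see e.g.\ \cite{BMRT, DEKK}. We know of no earlier
answer to either of Ghys's questions for PL groups in higher dimensions.

In place of continuity we use the idea by which Calegari and Rolfsen \cite{Calegari_Rolfsen} proved that
$\PL(I^n,\partial I^n)$ is locally indicable. The frontier of the fixed set of a PL map is a polyhedron of lower
dimension, and a group fixing a point of it acts piecewise projectively on the link. (Ye \cite{Ye} also
used germs at fixed points, to study PL actions of lattices on surfaces.) Here both the frontier and the
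link become new spaces on which to act, and we induct on their dimension.

\subsection{Statement of results}

Throughout, $M$ is a connected PL manifold without boundary, of dimension $m\ge 1$. We write $\PL_0(M)$ for
the group of PL homeomorphisms isotopic to the identity by a compactly supported PL isotopy, and $G_M$ for its
commutator subgroup. The letter $N$ denotes a polyhedron of dimension $n$, and $\PL_c(N)$ is its group of compactly
supported PL homeomorphisms.

In \S~\ref{section:background} we fix definitions and record some elementary facts about $G_M$. In
\S~\ref{section:commuting} we bound the number of commuting copies of $G_{\R^m}$ that can all move one
point of $N$. This is the heart of the paper. In \S~\ref{section:dimension} we deduce the first main theorem:

\begin{DimThm}
If there is a homomorphism $\PL_0(M) \to \PL_c(N)$ with nonabelian image, then $\dim M \le \dim N$.
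\end{DimThm}

For $m\le 2$ the group $\PL_0(M)$ is simple, by Epstein \cite{Epstein} and Nariman \cite{Nariman}, and so
``nonabelian'' may be replaced by ``nontrivial''. The theorem implies that $\PL(I^m,\partial I^m)$ embeds in
$\PL(I^n,\partial I^n)$ exactly when $m\le n$.

In \S~\ref{section:orbits} we turn to targets of arbitrary dimension. Let $C_k(M)$ denote the space of $k$-element
subsets of $M$. The form of the next statement is taken from the corresponding theorem of Chen and Mann
for $\Homeo_0(M)$.

\begin{OrbThm}
For any homomorphism $G_M \to \PL_c(N)$, each orbit is either a point or the image of a continuous injection from a
connected covering space of $C_k(M)$, for some $k$ with $km\le n$. The orbits with a given $k$ are the leaves of a flat
bundle over $C_k(M)$.
\end{OrbThm}

In \S~\ref{section:low} we show that the orbits are PL when $n<2m$, and give two applications.

\begin{CovThm}
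Suppose $m=n$, and $G_M \to \PL_c(N)$ is nontrivial. Then the complement of the global fixed set is an
equivariant finite PL covering of $M$.
\end{CovThm}

\begin{ExtThm}
Let $W$ be a compact connected PL manifold whose boundary $M$ is connected and has dimension at least 2. If the
action of $G_M$ on $M$ extends to an action on $W$ by PL homeomorphisms, then $W$ is homeomorphic to a ball.
\end{ExtThm}

When $W$ is a PL ball, coning provides such an extension. We end with some questions that our methods leave open.

\section{PL and piecewise projective groups}\label{section:background}

Our reference for PL topology is \cite{Rourke_Sanderson}.

\subsection{Definitions}

A {\em polyhedron} is the underlying space of a finite dimensional, locally finite simplicial complex with
finitely many components. For the sake of the induction we must allow more than PL maps in the target.

\begin{definition}[Piecewise projective]
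A homeomorphism of $N$ is {\em piecewise projective} if it has compact support, and there is a subdivision of $N$ each
of whose simplices is carried into a simplex of $N$ by a projective map. These homeomorphisms form a group containing
$\PL_c(N)$. From now on, an {\em action} on a polyhedron means an action by piecewise projective homeomorphisms.
A group {\em moves} a point if at least one of its elements does.
\end{definition}

\begin{notation}
For a homeomorphism $f$, we write $\supp(f)$ for the open set of points that it moves, $\fix(f)$ for the complement, and
$\fro(f)$ for their common frontier. We say $f$ is {\em supported in} $Q$ if $\supp(f)\subset Q$. The {\em link}
$\Lk(z)$ of $z\in N$ is the set of directions of segments starting at $z$. It is a compact polyhedron of dimension less than $n$.
\end{notation}

The following two observations are used in \cite{Calegari_Rolfsen} for PL maps.

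\begin{lemma}\label{lemma:frontier}
\leavevmode
\begin{enumerate}
\item If $f$ is piecewise projective, $\supp(f)$ is a finite union of open simplices of a subdivision of $N$. The set
$\fro(f)$ is a compact polyhedron of dimension less than $n$, and any group acting on $N$ and commuting with $f$ acts on $\fro(f)$.
\item If a group acts on $N$ and fixes $z$, then it acts on $\Lk(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The fixed set of a projective map is a finite union of projective subspaces. Hence $\fix(f)$ is a subpolyhedron, and
$\fro(f)$ is a nowhere dense subpolyhedron of the closure of $\supp(f)$. A commuting map preserves $\fix(f)$, and so its frontier.

(2) Projective maps take segments to segments. On each simplex with vertex $z$ of a suitable subdivision, the map induced on
directions is the projectivization of the derivative at $z$.
\end{proof}

\subsection{Commutator subgroups}

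\begin{notation}
A {\em cell} is an open subset of $M$ which is PL homeomorphic to $\R^m$. A {\em ball} is a compact PL $m$-ball. For a cell $B$ we have
$\PL_0(B)=\PL_c(B)$ by the Alexander trick, so $G_B$ is the commutator subgroup of $\PL_c(B)$. For an open set $U\subset M$, let $G_U$
be the group generated by the $G_B$ with $B\subset U$.
\end{notation}

We quote two classical theorems.

\begin{theorem}[Hudson--Zeeman \cite{Hudson_Zeeman}]\label{theorem:HZ}
Given an open cover of $M$, every element of $\PL_0(M)$ is a product of PL homeomorphisms, each supported in a ball contained in a
member of the cover.
\end{theorem}

\begin{theorem}[Epstein \cite{Epstein}]\label{theorem:Epstein}
The commutator subgroup of $\PL_0(M)$ is a nonabelian simple group. If $M=\R$ it is all of $\PL_c(\R)$.
\end{theorem}

In particular the two meanings of $G_M$ agree, since the $G_B$ generate a nontrivial normal subgroup of the commutator subgroup.
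The next lemma is standard, but we supply a proof.

\begin{lemma}\label{lemma:fragmentation}
\leavevmode
\begin{enumerate}
\item If $g\in G_B$ is supported in a ball $Q\subset B$, then $g\in G_D$ for every cell $D$ with $Q\subset D\subset B$.
\item If $U$ is the union of open sets $U_i$, then the $G_{U_i}$ generate $G_U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The element $g$ is a product of commutators of elements supported in some larger ball $Q'\subset B$. By the PL annulus theorem
there is a PL homeomorphism of $B$ which is the identity on $Q$ and takes $Q'$ into $D$. Conjugate by it.

(2) We may assume $U$ is a cell $B$. Let $H$ be the group generated by the $G_{U_i}$, and let $g\in G_B$. Then $g\in G_{\Int\, Q}$ for some
ball $Q\subset B$. Choose $h\in\PL_c(B)$ taking $Q$ into some $U_i$. By Theorem~\ref{theorem:HZ} we can write $h=h_r\cdots h_1$, where
$h_j\in \PL_c(D_j)$ and each $D_j$ is a cell lying in a member of the cover. Put $Q_0=Q$ and $Q_j=h_j(Q_{j-1})$.

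If $D_j\subset Q_{j-1}$ then $Q_j=Q_{j-1}$. Otherwise $h_j$ is conjugate in $\PL_c(D_j)$ to an element $h_j'$ supported in $D_j-Q_{j-1}$. Then
the commutator $h_j(h_j')^{-1}$ lies in $H$ and takes $Q_{j-1}$ to $Q_j$. So some element of $H$ takes $Q$ into $U_i$. It conjugates $g$
into $G_{U_i}$, and therefore $g\in H$.
\end{proof}

\subsection{Small elements}

Give $\R^m$ the sup norm. An element $g\in G_{\R^m}$ is {\em small} if $\Lip(g-\Id)\le 1/10$. If $g$ is a product of at most three
small elements or their inverses, then $\Lip(g-\Id)\le (10/9)^3-1<1$.

\begin{construction}[Truncating and doubling]\label{construction:truncate}
Let $u:\R^m\to\R^m$ and $\rho:\R^m\to[0,\infty)$ be PL, with Lipschitz constants at most $\epsilon<1$. Let $u^\rho$ be the map whose $j$th
coordinate is the median of $-\rho$, $u_j$ and $\rho$. Then $u^\rho$ is PL and $\Lip(u^\rho)\le\epsilon$, so $\Id+u^\rho$ is a PL homeomorphism. It is the
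identity where $\rho=0$, and equals $\Id+u$ where $\|u\|\le\rho$.

In particular a translation agrees on any bounded set with an element of $\PL_c(\R^m)$. So if $f\in\PL_c(\R^m)$ and $f'$ is its conjugate by a
translation, then $f(f')^{-1}\in G_{\R^m}$. When $f$ and $f'$ are supported in disjoint boxes, we call $f(f')^{-1}$ a {\em double} of $f$.
If $\Lip(f-\Id)\le 1/20$, the doubles of $f$ are small.
\end{construction}

\begin{lemma}\label{lemma:small}
Let $S\subset\R^m$ be bounded.
\begin{enumerate}
\item Every translation agrees on $S$ with a small element.
\item Every orientation-preserving affine map agrees on $S$ with a product of small elements.
\item If $O$ is a neighborhood of $x$, the small elements supported in $O$ take $x$ to every point sufficiently close to $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $A$ is affine and $\Lip(A-\Id)\le 1/40$. Truncate $A-\Id$ using $\rho(z)=\max(0,2R-\|z\|)/20$ with $R$ large, and take a double whose
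second half is far from $S$. The result is small and agrees with $A$ on $S$. This proves (1). It also proves (2), since such maps $A$ generate the
connected group of orientation-preserving affine maps. For translations of length at most 1 the supports can be kept in a fixed bounded set, and
(3) follows on conjugating by a homothety.
\end{proof}

Thus the orbits of $G_M$ on the connected manifold $C_k(M)$ are open, and so $G_M$ acts transitively on it.

\section{Commuting subgroups}\label{section:commuting}

Let $H_1,\dots,H_k$ be groups isomorphic to $G_{\R^m}$, with commuting actions on a polyhedron $N$ of dimension at most $n$. Our goal in this section is:

\begin{proposition}[Bounded multiplicity]\label{proposition:multiplicity}
There is a number $c(n)$ such that, if some point of $N$ is moved by each of $H_1,\dots,H_k$, then $k\le c(n)$.
\end{proposition}

\subsection{Finding a fixed point}

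To speak of frontiers we first need elements with fixed points. These come from the uncountability of the groups.

\begin{lemma}\label{lemma:not_free}
If $N$ is connected and $k>(n+1)^2$, then some nontrivial element of some $H_i$ fixes a point of $N$.
\end{lemma}
\begin{proof}
For $0<t<1$ let $A_t(x)=(1+t)x+t^2e_1$. For $s\ne t$ the map $A_s^{-1}A_t$ is a homothety with center $-(s+t)e_1$ and ratio different from 1.
So if $s,t,t'$ are distinct, $A_s^{-1}A_t$ and $A_s^{-1}A_{t'}$ do not commute. By Lemma~\ref{lemma:small} we can choose $a_t\in G_{\R^m}$ agreeing with
$A_t$ on a cube so large that words of length 8 in the $a_t^{\pm1}$ agree near $0$ with the same words in the $A_t^{\pm 1}$. Then
\begin{equation}\label{equation:noncommuting}
[a_s^{-1}a_t,\,a_s^{-1}a_{t'}]\ne 1 \quad\text{whenever } s,t,t' \text{ are distinct.}
\end{equation}
Let $a_{i,t}$ be the copy of $a_t$ in $H_i$.

We may assume $N$ is not a point. Fix a maximal simplex of $N$, of dimension $q\ge 1$, and consider the countable family of round open balls in its
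interior with rational centers and radii. Given a piecewise projective homeomorphism, any one of these balls contains another which is mapped
projectively into the interior of a maximal $q$-simplex. Now $N$ has only countably many simplices. Applying the pigeonhole principle for
$i=1,\dots,k$ in turn, and shrinking the ball each time, we obtain a single ball $O$, uncountable sets $I_i\subset(0,1)$, and maximal $q$-simplices
$\sigma_i$, such that for $t\in I_i$ the element $a_{i,t}$ maps $O$ into $\sigma_i$ by a projective map $P_{i,t}$.

The space of projective maps is second countable. So there is $s\in I_i$ such that every neighborhood of $P_{i,s}$ contains $P_{i,t}$ for uncountably many
$t\in I_i$. Choose two such parameters $t,t'$, distinct from each other and from $s$, and put
$$u_i=a_{i,s}^{-1}a_{i,t},\qquad v_i=a_{i,s}^{-1}a_{i,t'}.$$
On the ball concentric with $O$ of half the radius, $u_i$ and $v_i$ agree with elements of $\PGL(q+1,\R)$, which we can make as close to the identity as we like.
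Lift them to matrices $U_i,V_i\in\SL(q+1,\R)$ close to the identity. Near the center of $O$, the commutator $[u_i,v_j]$ is given by $[U_i,V_j]$.
For $i\ne j$ this matrix is therefore scalar, and being close to the identity it equals the identity.

Suppose $U_iV_i\ne V_iU_i$ for every $i$. Taking the Lie bracket of a relation $\sum_j c_jU_j=0$ with $V_i$ gives $c_i=0$. So the $U_i$ are
linearly independent, and $k\le(q+1)^2$, contrary to hypothesis. Hence $[u_i,v_i]$ fixes the center of $O$ for some $i$. This element is nontrivial
by \eqref{equation:noncommuting}.
\end{proof}

\subsection{Frontiers and links}

\begin{lemma}\label{lemma:direction}
Let $H$ be a perfect group acting on $N$ and fixing $z$. Suppose some $f\in H$ moves every point of a half-open segment $(z,w]$. Then $H$ moves
the direction of this segment in $\Lk(z)$.
\end{lemma}
\begin{proof}
Otherwise $H$ acts on the germ of the segment at $z$ by maps of the form $t\mapsto at/(1+bt)$. These form a solvable group, so this action is trivial.
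But then $f$ fixes an initial part of the segment.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:multiplicity}]
Define $c(0)=0$ and
$$c(n)=\max\bigl((n+1)^2,\,2c(n-1)+1\bigr).$$
Let $y$ be moved by every $H_i$. Each $H_i$ is infinite and simple, so it preserves every component of $N$. Replacing $N$ by the component of $y$, we may
assume $N$ is connected. Each $H_i$ acts faithfully on it. This disposes of the case $n=0$. We induct on $n$, and may assume $k>(n+1)^2$.

We claim there are $f_i\in H_i$ for which the set $\Omega=\bigcap_i\supp(f_i)$ is neither empty nor all of $N$. If some $H_i$ has a global fixed point,
choose the $f_i$ to be any elements moving $y$. If not, every point of $N$ is moved by every $H_i$. In this case take a nontrivial element $f_i$ with a
fixed point, as in Lemma~\ref{lemma:not_free}, and choose the other $f_j$ to move one given point of $\supp(f_i)$. This proves the claim.

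The set $\Omega$ is open, and is a finite union of open simplices of a subdivision. Since $N$ is connected, there is a point $z\notin\Omega$ and a segment
$(z,w]\subset\Omega$. Then $z\in\fro(f_i)$ for some $i$, say $i=1$. Let $J$ be the set of indices $j$ such that $H_j$ fixes $z$.

The groups $H_j$ with $j\notin J$ and $j\ne1$ act on $\fro(f_1)$ by Lemma~\ref{lemma:frontier}, and all of them move $z$. By induction there are at most $c(n-1)$ of
them. The groups $H_j$ with $j\in J$ act on $\Lk(z)$, and by Lemma~\ref{lemma:direction} all of them move the direction of $(z,w]$. So $|J|\le c(n-1)$ as well.
Thus $k\le 2c(n-1)+1$.
\end{proof}

\section{Dimension}\label{section:dimension}

In this section we prove:

\begin{theorem}[Dimension]\label{theorem:dimension}
If there is a homomorphism $\PL_0(M) \to \PL_c(N)$ with nonabelian image, then $m\le n$.
\end{theorem}

Such a homomorphism is nontrivial on $G_M$. So in this section and the next we fix an arbitrary action $\Phi$ of $G_M$ on $N$. We often write $gy$ for $\Phi(g)(y)$.

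\subsection{The configuration of a point}

Equivariant maps to spaces of finite subsets appear in \cite{Hurtado} and \cite{Chen_Mann}, and in Matte Bon's work \cite{MatteBon} on groups acting on Cantor sets.
In our setting the definition is as follows.

\begin{definition}[Configuration]
For $y\in N$, let $\pi(y)$ be the set of $x\in M$ such that $G_B$ moves $y$ for every cell $B$ containing $x$. Let $N_k$ be the set of $y$ for which $\pi(y)$ has exactly
$k$ elements.
\end{definition}

\begin{lemma}\label{lemma:configuration}
\leavevmode
\begin{enumerate}
\item The set $\pi(y)$ has at most $c(n)$ elements, and $\pi(gy)=g\pi(y)$ for $g\in G_M$.
\item For a cell $B$, the group $G_B$ moves $y$ if and only if $B$ meets $\pi(y)$. In particular $N_0$ is the global fixed set.
\item The set $\bigcup_{j\ge k}N_j$ is open, so $N_k$ is locally compact.
\item If $k\ge1$ and $N_k$ is nonempty, the map $\pi:N_k\to C_k(M)$ is continuous, surjective and open.
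\end{enumerate}
\end{lemma}
\begin{proof}
(1) Enclose any $k$ points of $\pi(y)$ in disjoint cells $B_i$, and apply Proposition~\ref{proposition:multiplicity} to the groups $G_{B_i}$. Equivariance
holds because $gG_Bg^{-1}=G_{gB}$.

(2) The set $M-\pi(y)$ is a union of cells $B$ such that $G_B$ fixes $y$. By Lemma~\ref{lemma:fragmentation}, $G_{M-\pi(y)}$ fixes $y$. The converse is the definition.

(3) By (2), the set of $y$ for which $\pi(y)$ meets a given cell is open. Apply this to small disjoint cells around the points of $\pi(y)$.

(4) The argument just given proves continuity, and surjectivity follows from transitivity on $C_k(M)$. For openness we use a Baire argument in the manner of
Effros \cite{Effros}. Choose countably many compact sets $Q_j\subset N_k$ which include a neighborhood basis at each point. The frontier of each compact set $\pi(Q_j)$ is
nowhere dense, so some $c\in C_k(M)$ lies on none of these frontiers. If $\pi(y)=c$ and $Q_j$ is a neighborhood of $y$, then $\pi(Q_j)$ is a neighborhood of $c$.
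So $\pi$ is open at every point of $\pi^{-1}(c)$. By equivariance and transitivity it is open everywhere.
\end{proof}

Openness lets us control points whose configuration touches the edge of a support.

\begin{lemma}\label{lemma:edge}
Let $g\in G_B$ be supported in a ball $Q\subset B$. If $\pi(y)$ is disjoint from the interior of $Q$, then $gy=y$.
\end{lemma}
\begin{proof}
If $\pi(y)$ is disjoint from $Q$, choose a cell $D$ with $Q\subset D\subset B-\pi(y)$. Then $g\in G_D$ by Lemma~\ref{lemma:fragmentation}, so $gy=y$. In general,
$\pi(y)$ is a limit of configurations disjoint from $Q$. Since $\pi$ is open on $N_k$, the point $y$ is a limit of points fixed by $g$.
\end{proof}

\subsection{Counting dimensions}

\begin{notation}\label{notation:box}
Given disjoint cells $B_1,\dots,B_k$, identify each with $\R^m$ by a PL homeomorphism. Regard $D=B_1\times\cdots\times B_k=\R^{km}$ as an open subset of $C_k(M)$, and put
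$$E=\pi^{-1}(D)\subset N_k,\qquad Y=\pi^{-1}(0)\subset E,\qquad K=G_{B_1}\times\cdots\times G_{B_k}.$$
The group $K$ preserves $E$. On $E$ we write $\pi=(\pi_1,\dots,\pi_k)$.
\end{notation}

\begin{proposition}\label{proposition:count}
Suppose the action is nontrivial, and let $k$ be the largest integer for which $N_k$ is nonempty. Then $km\le n$. The fiber $Y$ is an open subset of a subpolyhedron of $N$,
and $\dim Y\le n-km$. If $km=n$ then $Y$ is finite.
\end{proposition}
\begin{proof}
By maximality $N_k$ is open in $N$, and so is $E_0=\pi^{-1}((-1,1)^{km})$. Let $\xi$ be one of the $km$ coordinate functions, belonging to the factor $B_i$. Let
$Q_0=\{x\in[-1,1]^m : \xi(x)\ge0\}\subset B_i$. The map
$$x\mapsto x+\tfrac1{2}\,\textnormal{dist}(x,\R^m-Q_0)\,e_1$$
is a PL homeomorphism whose support is exactly the interior of $Q_0$. Let $f\in G_{B_i}$ be its double, formed with the translation by 3 in the $\xi$ direction. Then $f$ is supported
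in a box contained in $\{\xi\ge0\}$.

Let $y\in E_0$. If $\xi(\pi(y))>0$, then $f$ moves $\pi(y)$, and hence moves $y$. If $\xi(\pi(y))\le0$, then $fy=y$ by Lemma~\ref{lemma:edge}. Thus
$$\{y\in E_0:\xi(\pi(y))\le0\}=E_0\cap\fix(\Phi(f)).$$
The same reasoning applies to $-\xi$.

Enumerate the coordinates as $\xi_1,\dots,\xi_{km}$, and let $Z_j$ be the set of $y\in E_0$ at which $\xi_1\pi,\dots,\xi_j\pi$ all vanish. We have shown that $Z_j=E_0\cap P_j$, where
$N=P_0\supset P_1\supset\cdots$ are closed subpolyhedra. Since $\pi$ is open, $Z_j$ is nowhere dense in $Z_{j-1}$. A nowhere dense subpolyhedron has strictly smaller dimension, so
$\dim Z_j<\dim Z_{j-1}$. Finally $Z_{km}=Y$ is nonempty, which gives both inequalities.

If $km=n$, then $Y$ consists of isolated points of $P_{km}$. It lies in the support of $\Phi(g)$ for any $g$ that moves $0\in D$, and this support has compact closure. So $Y$ is finite.
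\end{proof}

Since $k\ge1$, this proves Theorem~\ref{theorem:dimension}.

\begin{corollary}
Let $m,n\ge 1$. The group $\PL(I^m,\partial I^m)$ is isomorphic to a subgroup of $\PL(I^n,\partial I^n)$ if and only if $m\le n$.
\end{corollary}
\begin{proof}
For necessity, take $M$ to be the interior of $I^m$, and $N=I^n$. Sufficiency is given by the suspension homomorphism of \cite{Calegari_Rolfsen}, recalled in Example~\ref{example:suspension}.
\end{proof}

\section{Orbits}\label{section:orbits}

We continue to use Notation~\ref{notation:box}, now for any $k\ge1$ with $N_k$ nonempty. The result of this section is:

\begin{theorem}[Orbits]\label{theorem:orbits}
Let $G_M$ act on $N$, and suppose $k\ge 1$ and $N_k$ is nonempty. Then $km\le n$, and the following hold.
\begin{enumerate}
\item There is a homeomorphism $\Psi:D\times Y\to E$ with $\pi\Psi(x,y)=x$, and $g\Psi(x,y)=\Psi(gx,y)$ for all $g\in K$.
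\item These charts make $\pi:N_k\to C_k(M)$ a flat bundle whose leaves are the orbits of $G_M$. So each orbit, with its leaf topology, is a connected covering space of $C_k(M)$.
\end{enumerate}
\end{theorem}

\subsection{Stabilizers}

The germ of a PL map at a fixed point can be complicated. The first step is to see that the fiber does not notice it.

\begin{lemma}\label{lemma:stabilizer}
Let $g\in G_{B_i}$ satisfy $\Lip(g-\Id)<1$, and let $y\in E$. If $g$ fixes $\pi_i(y)$, then $gy=y$.
\end{lemma}
\begin{proof}
Translate so that $\pi_i(y)=0$. Put $u=g-\Id$ and $\epsilon=\Lip(u)$, so that $\|u(z)\|\le\epsilon\|z\|$. Consider the two cones $O_\pm=\{z:\pm z_1=\|z\|\}$. Set
$$\rho(z)=\epsilon(\|z\|+z_1)/2,\qquad g'=\Id+u^\rho\in\PL_c(\R^m).$$
Then $g'$ is the identity on $O_-$ and equals $g$ on $O_+$. If $m=1$ then $g'\in G_{B_i}$ by Theorem~\ref{theorem:Epstein}. If $m\ge2$, replace $g'$ by a double whose second half is supported
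outside $O_+\cup O_-$. In both cases $g=g'g''$ with $g',g''\in G_{B_i}$, where $g'$ is the identity on $O_-$ and $g''$ is the identity on $O_+$.

The closure of the complement of $O_\pm$ in a large cube centered at $0$ is a ball with $0$ on its boundary. So $g'$ and $g''$ both fix $y$, by Lemma~\ref{lemma:edge}.
\end{proof}

\subsection{Flat bundles}

\begin{proof}[Proof of Theorem~\ref{theorem:orbits}]
The inequality $km\le n$ follows from Proposition~\ref{proposition:count}. We prove (1) in three steps. Call an element of $K$ small if all its components are small.

\medskip
{\em Step 1: the chart.} For $x,x'\in D$, choose a small $g\in K$ with $gx=x'$, and let $h_{x'x}:\pi^{-1}(x)\to\pi^{-1}(x')$ be the restriction of $\Phi(g)$. By Lemma~\ref{lemma:stabilizer},
applied to products of two or three small elements and their inverses, this is independent of $g$ and satisfies $h_{x''x'}h_{x'x}=h_{x''x}$. Define $\Psi(x,y)=h_{x0}(y)$. This is a bijection
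$D\times Y\to E$, and
\begin{equation}\label{equation:chart}
g\Psi(x,y)=\Psi(gx,y)
\end{equation}
whenever $g$ is a product of small elements.

\medskip
{\em Step 2: continuity.} For $v\in\R^{km}$ define bijections of $E$ by
$$\tau_v\Psi(x,y)=\Psi(x+v,y),\qquad \delta\Psi(x,y)=\Psi(x/2,y).$$
By Lemma~\ref{lemma:small} and \eqref{equation:chart}, these maps and their inverses agree with elements of $\Phi(K)$ over any bounded subset of $D$. So they are homeomorphisms. The space $E$ is
locally compact and second countable. Hence $\Homeo(E)$ is a Polish group, under uniform convergence on the one-point compactification.

We claim the homomorphism $\tau:\R^{km}\to\Homeo(E)$ has closed graph. It is enough to show that if $v_j\to0$ and $\tau_{v_j}\to a$, then $a=\Id$. Now $a$ preserves each fiber of $\pi$, and commutes with
every $\tau_v$. Thus $a\Psi(x,y)=\Psi(x,ay)$, and so $a$ commutes with $\delta$. Therefore
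$$\tau_{v_j/2}=\delta\tau_{v_j}\delta^{-1}\longrightarrow\delta a\delta^{-1}=a.$$
Squaring gives $a=a^2$, which proves the claim.

A homomorphism of Polish groups with closed graph is Borel, and hence continuous \cite[9.10 and 14.12]{Kechris}. So $\Psi(x,y)=\tau_x(y)$ is continuous, and so is its inverse
$e\mapsto(\pi(e),\tau_{-\pi(e)}(e))$.

\medskip
{\em Step 3: arbitrary elements.} Let $g\in K$ and $y\in Y$. Write $g\Psi(x,y)=\Psi(gx,\varphi(x))$, where $\varphi:D\to Y$ is continuous by Step 2.

Suppose $g$ is affine near $x_0$. By Lemma~\ref{lemma:small} there is a product $g'$ of small elements that agrees with $g$ near $x_0$. Then $g''=(g')^{-1}g$ is the identity on a product neighborhood
$O_1\times\cdots\times O_k$ of $x_0$, and there $g''\Psi(x,y)=\Psi(x,\varphi(x))$. The element $g''$ commutes with every small $h\in K$ whose $i$th component is supported in $O_i$ for each $i$. By \eqref{equation:chart}
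this gives $\varphi(hx_0)=\varphi(x_0)$. By Lemma~\ref{lemma:small}(3), $\varphi$ is constant near $x_0$.

So $\varphi$ is locally constant outside finitely many hyperplanes. Being continuous, it takes finitely many values on the connected set $D$, and is constant. When all the components of $x$ are large, $\varphi(x)=y$
by Lemma~\ref{lemma:edge}. Thus \eqref{equation:chart} holds for all $g\in K$, and (1) is proved.

\medskip
For (2), observe that the plaques $\Psi(D\times\{y\})$ are exactly the orbits of $K$ on $E$. If we shrink the cells $B_i$, the new plaques are open subsets of the old ones. So the charts define a flat bundle, and $G_M$ permutes
its leaves. Each leaf is a connected covering space of $C_k(M)$, and lies in a single orbit because every plaque does.

Conversely, let $L$ be the leaf through $y$. Each point of $M$ lies in a cell $B$ which either misses $\pi(y)$, or is one of $k$ disjoint cells around the points of $\pi(y)$. In both cases $G_By\subset L$, so $G_B$ preserves $L$.
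These groups generate $G_M$ by Lemma~\ref{lemma:fragmentation}. Hence $L$ is an orbit.
\end{proof}

\subsection{Examples}

\begin{example}[Products]
If $M$ is closed, the diagonal action on $M^k$ is PL, and $\pi(x_1,\dots,x_k)=\{x_1,\dots,x_k\}$. So the bound $km\le n$ is sharp.
\end{example}

\begin{example}[Foliated bundles]
Suppose $M$ is closed and $\pi_1(M)$ has trivial center. Lifting isotopies gives an action of $\PL_0(M)$ on the universal cover $\widetilde M$ which commutes with the deck group. So any PL action of $\pi_1(M)$ on a compact
polyhedron $Y$ gives a PL action of $\PL_0(M)$ on $(\widetilde M\times Y)/\pi_1(M)$. The flat bundle can therefore have nontrivial holonomy.
\end{example}

\begin{example}[Suspension]\label{example:suspension}
Let $I=[-1,1]$. The suspension of $f\in\PL(I^m,\partial I^m)$ is the map
$$(x,t)\mapsto\bigl((1-|t|)\,f(x/(1-|t|)),\,t\bigr)$$
on the open bipyramid $\|x\|+|t|<1$, extended by the identity to $I^{m+1}$. Here $N_1$ is the open bipyramid, and $\pi(x,t)=x/(1-|t|)$. So $\pi$ need not be PL, even when the action is.
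\end{example}

\section{Actions in low codimension}\label{section:low}

When $n<2m$ we have $N=N_0\cup N_1$, and $N_1$ is an open subset of $N$ which is a flat bundle over $M$.

\subsection{Regularity of orbits}

\begin{proposition}\label{proposition:regularity}
Suppose $n<2m$ and $G_M$ acts on $N$ by PL homeomorphisms. Then for every cell $B=\R^m$ and every $y\in Y$, the plaque $s(x)=\Psi(x,y)$ is a PL embedding of $\R^m$ in $N$.
\end{proposition}
\begin{proof}
For $0<\lambda\le1$ let $R_\lambda$ be the radial contraction by the factor $\lambda$ towards $y=s(0)$, defined in the star of $y$. If $g\in G_B$ fixes $0$, then $\Phi(g)$ is a PL map fixing $y$. So it commutes with all the $R_\lambda$
on some cone neighborhood of $y$, which we may take inside the open set $E$.

First let $g$ be equal to $x\mapsto x/2$ near $0$. For $x$ near $0$, the points $g^js(x)=s(x/2^j)$ remain in the cone neighborhood and converge to $y$. Hence $g^jR_\lambda s(x)=R_\lambda s(x/2^j)$ also converges to $y$. But $g$ preserves the
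$Y$ coordinate on $E$. It follows that $R_\lambda s(x)$ lies in the plaque, so we can write
$$R_\lambda s(x)=s(r_\lambda(x)),\qquad\text{where } r_\lambda=\pi R_\lambda s.$$
This holds on a neighborhood of $0$ independent of $\lambda$.

Next let $g$ agree near $0$ with an arbitrary $A\in\GL^+(m,\R)$. We find that $r_\lambda A=Ar_\lambda$ near $0$. Using the case $A=\frac12\Id$, extend $r_\lambda$ to all of $\R^m$ so that $r_\lambda(x/2)=r_\lambda(x)/2$. The extension commutes with
$\GL^+(m,\R)$ everywhere. For $v\ne0$, the stabilizer of $v$ in this group fixes only the multiples of $v$. So $r_\lambda$ acts on the ray through $v$ by a scalar. This scalar is continuous and multiplicative in $\lambda$, and tends to $0$ with
$\lambda$. Hence it is a positive power of $\lambda$. In other words, for each direction there is $\beta>0$ such that
\begin{equation}\label{equation:power}
s(tv)-s(0)=t^\beta\,(s(v)-s(0))\qquad (0\le t\le1)
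\end{equation}
for all $v$ in that direction lying in a fixed neighborhood of $0$.

The same argument applies at every base point $x\in\R^m$. The exponent at $x$ in the direction $v$ is the order of vanishing of the distance from $s(x)$ to $s(x+tv)$ as $t\to0^+$. It does not depend on $x$, because translations of the plaque are
locally restrictions of PL homeomorphisms of $N$, and these are locally bi-Lipschitz. At the base point $v/2$, formula \eqref{equation:power} shows that the exponent is 1. So $\beta=1$ always.

Thus every point has a cone neighborhood on which $s$ is linear along rays. This is the definition of a PL map \cite[Chapter 1]{Rourke_Sanderson}.
\end{proof}

\subsection{Equal dimensions}

\begin{theorem}[Covering]\label{theorem:covering}
Suppose $m=n$ and $G_M$ acts nontrivially on $N$. Then the complement $N_1$ of the global fixed set is an equivariant finite covering of $M$. If the action is PL, so is the covering map.
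\end{theorem}
\begin{proof}
The fiber $Y$ is finite by Proposition~\ref{proposition:count}. Now apply Theorem~\ref{theorem:orbits} and Proposition~\ref{proposition:regularity}.
\end{proof}

\begin{corollary}
Let $M$ and $N$ be closed connected PL manifolds of the same dimension, and let $\Phi:\PL_0(M)\to\PL(N)$ have nonabelian image. Then there is a finite PL covering $\pi:N\to M$ with $\pi\Phi(g)=g\pi$ for all $g$. If $M$ is simply connected,
$\Phi$ is conjugation by a PL homeomorphism.
\end{corollary}
\begin{proof}
The set $N_1$ is nonempty, open and compact, so it equals $N$. The identity $gG_Bg^{-1}=G_{gB}$ shows that $\pi$ is equivariant for all of $\PL_0(M)$.
\end{proof}

\subsection{Extending actions from the boundary}

\begin{theorem}[Extension]\label{theorem:extension}
Let $W$ be a compact connected PL manifold whose boundary $M$ is connected and has dimension $m\ge2$. If the action of $G_M$ on $M$ extends to an action on $W$ by PL homeomorphisms, then $W$ is homeomorphic to a ball.
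\end{theorem}
\begin{proof}
Since $m+1<2m$, we have $W=W_0\cup W_1$. The open set $W_1$ is a bundle over $M$, and $\pi$ is the identity on $M\subset W_1$. By Proposition~\ref{proposition:count} the fiber $Y$ is locally a graph. The product $\R^m\times Y$ is an
$(m+1)$-manifold whose boundary is a single plaque. So by local homology, $Y$ is a 1-manifold with exactly one boundary point. The component $V$ of $W_1$ that contains $M$ is therefore a $[0,1)$-bundle over $M$, and is homeomorphic to $M\times[0,1)$.

As $V$ is not compact, it has a frontier point $z$. This is a global fixed point in the interior of $W$. Choose $y_j\in V$ converging to $z$ such that $\pi(y_j)$ converges to some $x\in M$, and choose $f\in G_M$ moving $x$. Then $f$ moves $y_j$
for large $j$, so there is a segment $(z,w]$ in the support of $\Phi(f)$. By Lemma~\ref{lemma:direction}, $G_M$ acts nontrivially on the $m$-sphere $\Lk(z)$. By Theorem~\ref{theorem:covering}, the set of points of $\Lk(z)$ that it moves is a finite
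covering of $M$. This set is compact and open, so it is the whole sphere. Thus $S^m$ covers $M$.

By compactness, there are finitely many elements of $G_M$ with no common fixed point in $\Lk(z)$. Their common fixed set in $W$ is a polyhedron containing no segment that starts at $z$. So $z$ is isolated in $W_0$, and a connected punctured neighborhood
of $z$ lies in $V$. This holds for every frontier point of $V$. Therefore the closure of $V$ is open, and equals $W$. Since $V$ has only one end, $W-V$ is a single point.

So $W$ is homeomorphic to the cone on $M$. The cone point has arbitrarily small simply connected punctured neighborhoods, because $\dim W\ge3$. Hence $M$ is simply connected. It follows that $M$ is homeomorphic to $S^m$, and $W$ to a ball.
\end{proof}

\subsection{Questions}

Our use of uncountability in Lemma~\ref{lemma:not_free}, and of transitivity in Lemma~\ref{lemma:configuration}, means that the proofs say nothing about finitely generated groups.

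\begin{question}
For each $m$, is there a finitely generated subgroup of $\PL(I^m,\partial I^m)$ with no faithful PL action on a compact polyhedron of smaller dimension?
\end{question}

We have also assumed throughout that each element acts with compact support, and we have proved that orbits are PL only when $n<2m$.

\begin{question}
Does Theorem~\ref{theorem:dimension} hold without the assumption of compact support in $N$? Are the orbits of a PL action of $G_M$ always PL immersed?
\end{question}

\end{document}
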